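\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Quot}{Quot}
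\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}

\title{The PT-DT correspondence for solid partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $K$-theoretic DT/PT vertex correspondence for toric Calabi--Yau fourfolds, conjectured by Cao, Kool and Monavari: a signed, weighted count of solid partitions equals the corresponding count of stable pairs times Nekrasov's analogue of MacMahon's function. The signs are explicit. Our identity holds for arbitrary asymptotics, including four legs, where the stable pairs have moduli, and asymptotics along coordinate planes, as in a conjecture of Bae, Kool and Park. The main tools are a system of isotropic matrix equations built from the free resolution of a monomial ideal, and two stratifications of its solution space.
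\end{abstract}

\section{Introduction}

The Donaldson--Thomas (DT) and Pandharipande--Thomas (PT) invariants of a toric Calabi--Yau variety are assembled from local series called \emph{vertices}. In dimension three these count plane partitions and labelled box configurations \cite{MNOP,PT}. Jenne, Webb and Young \cite{JWY} proved that the two counts differ by MacMahon's function, and Kuhn, Liu and Thimm \cite{KLT} proved the $K$-theoretic refinement.

In dimension four the DT vertex is a sum over solid partitions, each weighted by a square root of a rational function. In 2019 Cao and Kool \cite{CK}, and in $K$-theory Cao, Kool and Monavari \cite{CKM}, conjectured that the square roots can be chosen so that the two vertices again differ by a universal factor. To our knowledge this had only been verified to low order. In this paper we prove it.

We allow four arbitrary legs, and also infinitely many boxes along the six coordinate planes. Such asymptotics are recorded by a monomial ideal $I\subseteq S=\C[x_1,x_2,x_3,x_4]$, which we call a \emph{boundary condition}. The DT vertex $V_I(q)$ sums over the ways of adding finitely many boxes to the staircase of $I$ (see Section~\ref{sec:DTbox}). The PT vertex $W_I(q)$ sums over torus-fixed submodules of a local cohomology module of $S/I$ (see Section~\ref{sec:PTbox}). Both have constant term $1$, and their coefficients depend on variables $y$ and $t_1,\dots,t_4$ with $t_1t_2t_3t_4=1$. Write $[w]=w^{1/2}-w^{-1/2}$.

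\begin{thm}\label{thm:main}
For every boundary condition $I$,
\[
V_I(q)=M(q)\,W_I(q),\qquad\text{where}\quad
M(q)=\Exp\left(\frac{[t_1t_2][t_1t_3][t_2t_3][y]}{[t_1][t_2][t_3][t_4]\,[y^{1/2}q][y^{1/2}q^{-1}]}\right).
\]
\end{thm}

Here $\Exp f=\exp\sum_{k\ge1}f(t^k,y^k,q^k)/k$, expanded in $q$. The case $I=S$, where $W_I=1$, is the formula of Nekrasov and Piazzalunga \cite{Nek,NP}, first proved by Kool and Rennemo \cite{KR}.

\begin{cor}\label{cor:conj}
\begin{enumerate}
\item[(i)] Let $\mu=(\mu_1,\dots,\mu_4)$ be finite plane partitions, at most two of them nonempty. There are signs for which the vertices of \cite{CKM} satisfy $\mathsf V^{\rm DT}_\mu=\mathsf V^{\rm PT}_\mu\,\mathsf V^{\rm DT}_\varnothing$ and $\mathsf V^{\rm DT}_\varnothing=M(q)$.
\item[(ii)] The same holds for the DT and $\mathrm{PT}_0$ vertices of \cite{BKP}, for all asymptotics for which the $\mathrm{PT}_0$ pairs fixed by the Calabi--Yau torus are reduced isolated points.
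\end{enumerate}
\end{cor}

Part (i) is the correspondence conjectured in \cite[\S1.2]{CKM}. By \cite[\S1.2, \S1.5]{CKM} it implies the cohomological vertex conjecture of \cite{CK}. It also implies the $K$-theoretic DT/PT correspondence, for suitable signs, on every toric Calabi--Yau fourfold in every curve class with isolated fixed stable pairs; this covers all toric local curves and local surfaces. Part (ii) is the correspondence of \cite[Conjecture 6.17]{BKP}, under the stated hypothesis on fixed points.

The proof rests on two chains of correspondences between torus-fixed objects:
\begin{align*}
\text{solid partitions}\ &\leftrightarrow\ \text{quotients of }I&&\leftrightarrow\ \text{cyclic solutions},\\
\text{stable pairs}\ &\leftrightarrow\ \text{submodules of }H^1_\m(S/I)&&\leftrightarrow\ \text{cocyclic solutions}.
\end{align*}
The solutions on the right belong to one and the same system of matrix equations. We form a generating series $\Phi_I$ from all solutions. Sorting them by their failure to be cyclic expresses $\Phi_I$ through $V_I$ (Section~\ref{sec:DT}). Sorting them by their failure to be cocyclic expresses it through $W_I$ (Section~\ref{sec:PT}).

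The new ingredient is the system itself (Section~\ref{sec:model}). In dimension four the equations must be isotropic for a quadratic form, and those read off from a resolution of $I$ are not. We cancel the error at the cost of a constant factor. An elementary property of monomial ideals shows that this factor is nonzero, and also that no unwanted fixed solutions appear.

For $I=S$ our equations are those of \cite{KR}. Quivers framed by the equations of a curve appear in work of Davison and Ricolfi \cite{DR}. Kimura and Noshita \cite{KN} proposed that one contour integral, taken in two chambers, gives both vertices; our two stability conditions correspond to their chambers. Liu \cite{Liu} described the fixed loci with three and four legs and proposed a vertex for them. General wall-crossing formulas for fourfolds are developed in \cite{Bo,BKLT}, but we do not use them. We do use the stratification method of Teleman \cite{Tel,TW}, and the Koszul complex of Polishchuk and Vaintrob \cite{PV} as a form of the square root Euler class of Oh and Thomas \cite{OT}.

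We do not prove the uniqueness of the signs, which is also conjectured in \cite{CKM}, and we do not compare them with orientations of global moduli spaces. When the fixed pairs are not isolated, $W_I$ is defined by an intrinsic formula (Definition~\ref{def:family}). We show that this formula is the square root Euler class contribution of our equations. We have not compared it with the definition in \cite{Liu} or with the class induced by a global moduli space. Corollary~\ref{cor:conj} does not involve this case.

\section{Definitions}\label{sec:defs}

Let $\m\subset S$ be the ideal of the origin and let $\one=(1,1,1,1)$. The torus $\TT=(\C^*)^4$ acts on $x^u$ with character $t^u$. Put $\kappa=t^{\one}$ and $T=\ker\kappa$. A degree $u\in\Z^4$ is \emph{diagonal} if $u\in\Z\one$, that is, if $t^u$ is trivial on $T$.

We enlarge both tori by a factor $\C^*$ with character $y$, acting trivially on all varieties. We also pass to covers on which fourth roots of the $t_i$ and of $y$ exist, without changing notation. Thus ``on $T$'' and ``$\kappa\to1$'' mean $\kappa^{1/4}=1$.

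We identify representations with their characters and write $\bar N$ for the dual of $N$. Extend the bracket by $[N+N']=[N][N']$; in particular $[1]=0$. For virtual equivariant bundles this reads $[N]=\det(N)^{1/2}\wedge_{-1}\bar N$. In every product of brackets that we evaluate, the total determinant is a character times even powers of determinants of tautological bundles, so it has an evident square root.

Write $G_0$ for the Grothendieck group of equivariant coherent sheaves. We use two results of Thomason \cite{Tho} about a torus $\mathsf H$ acting on a scheme $X$ of finite type.
\begin{enumerate}
\item[(T1)] The pushforward $G_0(X^{\mathsf H})\to G_0(X)$ becomes an isomorphism after inverting the nonzero elements of the representation ring.
\item[(T2)] Suppose a subtorus $\mathsf H'$ acts trivially on $X$, and $N$ is an equivariant bundle with no $\mathsf H'$-fixed part. Then $\wedge_{-1}N$ acts invertibly on $G_0(X)$ after inverting the elements of the representation ring that are nonzero on $\mathsf H'$.
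\end{enumerate}
If $X^{\mathsf H}$ is proper, (T1) defines an Euler characteristic $\chi(X,-)$ with values in rational functions. It is compatible with proper pushforward and with products.

\begin{defn}
A \emph{boundary condition} is a monomial ideal $I\subseteq S$ such that $S/I$ has dimension at most $2$ and has no nonzero submodule of finite length. We allow $I=S$. The \emph{staircase} of $I$ is $\pi_I=\{u\in\Z_{\ge0}^4: x^u\notin I\}$.
\end{defn}

For example, let $\mu_1,\dots,\mu_4\subset\Z^3_{\geq0}$ be finite plane partitions. Put
\[
\Cyl_i=\{u\in\Z^4:(u_j)_{j\ne i}\in\mu_i\},\qquad \Cyl_i^+=\Cyl_i\cap\Z^4_{\ge0},\qquad \Cyl_i^-=\Cyl_i\setminus\Cyl_i^+.
\]
Then $\bigcup_i\Cyl_i^+$ is the staircase of a boundary condition, said to have \emph{legs} $\mu_1,\dots,\mu_4$.

Fix a boundary condition $I$. By the Auslander--Buchsbaum formula its minimal graded free resolution has the form
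\[
0\to S\otimes E_2\xrightarrow{\ \psi\ }S\otimes E_1\xrightarrow{\ \varphi\ }S\otimes E_0\to I\to0 .
\]
We index homogeneous bases of $E_0,E_1,E_2$ by $a,b,c$ respectively, and use the same letters for their degrees. Thus
\[
e_a\mapsto x^a,\qquad \varphi(e_b)=\sum_a\varphi_{ab}\,x^{b-a}e_a,\qquad \psi(e_c)=\sum_b\psi_{bc}\,x^{c-b}e_b,
\]
with scalars $\varphi_{ab},\psi_{bc}$. Put $r_i=\dim E_i$ and $E=E_0-E_1+E_2$. Since $I$ agrees with $S$ in codimension one,
\begin{equation}\label{eq:rankdet}
r_0-r_1+r_2=1,\qquad \det E=1 .
\end{equation}

\begin{lem}\label{lem:res}
For every $c$ we have $x^{c-\one}\notin I$. The scalar matrix $(\psi_{bc})$ is injective.
\end{lem}
\begin{proof}
If $x^{c-\one}\in I$, the degree $c$ part of the Koszul complex of $I$ is the augmented chain complex of a simplex. It is exact, so $\operatorname{Tor}_2(I,\C)_c=0$, a contradiction. Near the point $(1,1,1,1)$ the module $I$ is free, so the resolution splits there and $\psi$ is injective on the fibre.
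\end{proof}

For a finite-dimensional $\TT$-representation or an equivariant bundle $K$, put
\[
v(K)=\bar E K-(1-t_1^{-1})(1-t_2^{-1})(1-t_3^{-1})\,K\bar K,\qquad \tilde v(K)=v(K)-y\bar K .
\]
Then $v+\kappa^{-1}\bar v$ is the change in the virtual tangent character when $K$ is added to $S/I$.

\begin{defn}\label{def:wt}
Let $K$ be a representation of dimension $n$, and let $v_j$ be the coefficient of $\kappa^j$ in $v(K)$. If $\sum_jv_j\le0$, the \emph{weight} of $K$ is the function on $T$ given by
\[
\wt(K)=(-1)^{\,n+\sum_{j\ge0}v_j}\,[-v(K)]\,[y\bar K].
\]
It vanishes if $\sum_j v_j<0$.
\end{defn}

We also need weights for families. Let $Y$ be a projective $\TT$-scheme, embedded equivariantly with ideal $\cJ$ in a smooth quasi-projective variety $A$. The $K$-theoretic Fulton class of $Y$ is
\[
\mathfrak F_Y(z)=\wedge_{-z}(\Omega_A|_Y)\cdot\sum_{j\ge0}z^j\,\cJ^j/\cJ^{j+1}.
\]
It does not depend on $A$ \cite{Th}; the proof, by the exact sequence of normal cones, is equivariant. For smooth $Y$ it equals $\wedge_{-z}\Omega_Y$.

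Let $\mathcal P$ be an equivariant bundle surjecting onto $\cJ/\cJ^2$, and let $\mathcal G$ be a finitely generated graded module over $\bigoplus\cJ^j/\cJ^{j+1}$. The Koszul complex shows that $\wedge_{-z}(\mathcal P)\sum_jz^j\mathcal G_j$ is a polynomial in $z$. Since $\kappa^{1/2}$ is not of the form $t^u$ with $u\in\Z^4$, the class $\wedge_{-1}(\kappa^{-1/2}\mathcal P)$ is invertible after localization. Hence
\begin{equation}\label{eq:regular}
\textstyle\sum_jz^j\mathcal G_j\ \text{ is a rational function of $z$ which is regular at } z=\kappa^{-1/2}.
\end{equation}

\begin{defn}\label{def:family}
Let $Y$ be as above, with $T$ acting trivially, and let $K$ be a $\TT$-equivariant bundle of rank $n$ on $Y$. Put
\[
\wt(Y,K)=(-1)^n\lim_{\kappa\to1}\chi\Big(Y,\ \mathfrak F_Y(\kappa^{-1/2})\,\big[-\kappa^{1/2}\,\tilde v(K)\big]\Big).
\]
\end{defn}

Proposition~\ref{prop:loc} shows that in our cases the limit exists, and that it agrees with Definition~\ref{def:wt} at reduced isolated points.

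Finally, we state the identity that governs both vertices. We will construct series $\Phi_I(q)$ and $\Psi(q)$ with constant term $1$, where $\Psi$ is independent of $I$ and $y$, such that
\begin{equation}\label{eq:key}
V_I(q)\,\Psi(-qy^{1/2})=\Phi_I(q)=W_I(q)\,\Psi(-qy^{-1/2}).
\end{equation}

\section{The matrix model}\label{sec:model}

\subsection{The equations}

Let $K=\C^n$, $G=GL(K)$ and $\g=\End K$. Consider the representation of $G\times\TT$
\[
R_n=\bigoplus_{i=1}^4t_i^{-1}\End K\ \oplus\ \Hom(E_0,K)\ \oplus\ \kappa^{-1}\Hom(K,E_2).
\]
A point consists of matrices $B_1,\dots,B_4$, vectors $f_a\in K$ and covectors $g_c\in\bar K$. Give $B_i$ the degree of $x_i$, give $f_a$ degree $a$, and give $g_c$ degree $\one-c$. A homogeneous expression of degree $d$ is then an equivariant map to a representation twisted by $t^{-d}$. Write $B^u=B_1^{u_1}B_2^{u_2}B_3^{u_3}B_4^{u_4}$.

A \emph{moment} is a function $g_c\,w\,f_a$, where $w$ is a word in the $B_i$.

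\begin{lem}\label{lem:positive}
If a moment has diagonal degree $j\one$, then $j\ge1$.
\end{lem}
\begin{proof}
We have $a+\deg w=c+(j-1)\one$, and this is the exponent of a monomial of $I$. If $j\le0$ then $x^{c-\one}\in I$, contrary to Lemma~\ref{lem:res}.
\end{proof}

For $(i,j,k)$ a cyclic permutation of $(1,2,3)$, put
\[
\Gamma_i=B_jB_k-B_kB_j,\qquad \Gamma_i'=B_iB_4-B_4B_i .
\]
The Jacobi identity gives $\sum_i\tr(\Gamma_i\Gamma_i')=0$. For each $b$ put
\[
\rho_b=\sum_a\varphi_{ab}B^{b-a}f_a\in K,\qquad \sigma_b=\sum_c\psi_{bc}\,g_cB^{c-b}\in\bar K .
\]
Since $\varphi\psi=0$, each noncommutative polynomial $\sum_b\varphi_{ab}\psi_{bc}B^{c-b}B^{b-a}$ lies in the ideal generated by the commutators. Therefore
\[
\sum_b\sigma_b\rho_b=\sum_{i=1}^3\tr\big(\Gamma_i\Theta_i'+\Gamma_i'\Theta_i\big),
\]
where $\Theta_i$ and $\Theta_i'$ are linear combinations of matrices $w'f_a\,g_cw$, homogeneous of the same degrees as $\Gamma_i$ and $\Gamma_i'$. We choose these expressions once, independently of $n$.

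The trace of a product of two matrices $w'f_ag_cw$ is a product of two moments. So
\[
\sum_i\tr(\Theta_i\Theta_i')=\sum_\alpha m_\alpha m_\alpha',\qquad \deg m_\alpha+\deg m'_\alpha=\one,
\]
for a finite list of scalar multiples of moments that is independent of $n$. By Lemma~\ref{lem:positive}, no $m_\alpha$ has diagonal degree, because $j$ and $1-j$ cannot both be positive. Thus
\[
U=\sum_\alpha t^{-\deg m_\alpha}\qquad\text{satisfies}\qquad [U]\ne0\text{ on }T .
\]

Now define
\[
\Lambda_n=\bigoplus_{1\le j<k\le3}(t_jt_k)^{-1}\End K\ \oplus\ \Hom(E_1,K)\ \oplus\ U\ \oplus\ y\bar K,
\]
and equivariant maps $s:R_n\to\Lambda_n$ and $s':R_n\to\kappa^{-1}\bar\Lambda_n$ by
\[
s=(\Gamma-\Theta,\ \rho,\ m,\ 0),\qquad s'=(\Gamma'-\Theta',\ \sigma,\ -m',\ 0).
\]
The identities above give
\[
\langle s,s'\rangle=-\sum_i\tr(\Gamma_i\Theta_i'+\Gamma'_i\Theta_i)+\sum_i\tr(\Theta_i\Theta'_i)+\sum_b\sigma_b\rho_b-\sum_\alpha m_\alpha m_\alpha'=0 .
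\]
Let $Z_n\subseteq R_n$ be the scheme $s=s'=0$.

We also use the \emph{unframed} model. Here $R_n^\circ$ and $\Lambda^\circ_n$ consist only of the $\End K$ summands, $s=\Gamma$, $s'=\Gamma'$, and $Z_n^\circ$ is the commuting scheme.

\subsection{Torus-fixed solutions}

\begin{lem}\label{lem:moments}
If all moments of non-diagonal degree vanish on a subscheme of $Z_n$, then all moments vanish on it.
\end{lem}
\begin{proof}
We show by induction on $k\ge1$ that the moments of degree $k\one$ vanish.

Interchange two adjacent letters in such a moment. By the equations $\Gamma=\Theta$ and $\Gamma'=\Theta'$, it changes by a combination of products of two moments with total degree $k\one$. In each product, either both degrees are non-diagonal, or by Lemma~\ref{lem:positive} both have the form $j\one$ with $1\le j<k$. So each product vanishes. Hence a moment $g_cwf_a$ of degree $k\one$ depends only on $c$ and $a$; call it $\nu_{ca}$.

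Fix $c$ and put $d=c+(k-1)\one$. The $\nu_{ca}$ with $a\le d$ define a linear function on $(S\otimes E_0)_d$. The equations $\rho_b=0$ for $b\le d$ show that it kills the image of $\varphi$. It therefore factors through the line $I_d$, so $\nu_{ca}=\nu_c$ is independent of $a$.

For each $b$ choose $a\le b$, and evaluate the equation $\sigma_b=0$ on the vector $B^{b-a+(k-1)\one}f_a$. This gives $\sum_c\psi_{bc}\nu_c=0$. By Lemma~\ref{lem:res}, every $\nu_c$ vanishes.
\end{proof}

\begin{lem}\label{lem:origin}
The origin is the only $T$-fixed point of $Z_n\git G$, and likewise of $Z_n^\circ\git G$.
\end{lem}
\begin{proof}
The $G$-invariant functions on $R_n$ are generated by moments and traces of words \cite{Pro}. Take $(B,f,g)\in Z_n$ over a $T$-fixed point. The generators of non-diagonal degree vanish there, so all moments vanish by Lemma~\ref{lem:moments}.

Traces of the form $\tr(w\Theta_iw')$ and $\tr(w\Theta'_iw')$ are combinations of moments. Hence the trace vanishes on the commutator ideal of the algebra generated by the $B_i$. That ideal is therefore nilpotent, and the $B_i$ are simultaneously triangular. Since $\tr B_i^k=0$ for all $k\geq1$, they are strictly triangular, and all traces of nonempty words vanish. The unframed case is the same.
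\end{proof}

\subsection{Euler characteristics}

Let $\Kos$ be $\wedge^\bullet\bar\Lambda_n\otimes\cO_{R_n}$ with the operator $\iota_s+s'\wedge$. Its square is $\langle s,s'\rangle=0$, so this is a $\Z/2$-graded complex, equivariant for $G\times T$. Multiplication by any component of $s$ or $s'$ is null-homotopic. So the cohomology defines a class
\[
\{\Kos\}=H^{\rm even}-H^{\rm odd}\in G_0(Z_n).
\]

This construction commutes with restriction. If $A'$ is a smooth invariant closed subvariety of the ambient space, the derived restriction of $\{\Kos\}$ is $\{\Kos|_{A'}\}$, as a class supported on the zero scheme. To see this, tensor $\Kos$ with a finite locally free resolution of $\cO_{A'}$ and compare the two spectral sequences.

Put $N_n=R_n-\g-\Lambda_n$ and $N_n^\circ=R_n^\circ-\g-\Lambda_n^\circ$. By \eqref{eq:rankdet}, $\det N_n$ is $(\det K)^{2-2r_2}$ times a character of the torus. Define
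\[
\xi_n=(-1)^{nr_2}\,[U]^{-1}\det(N_n)^{-1/2}\,\{\Kos\},\qquad
\xi^\circ_n=\det(N^\circ_n)^{-1/2}\,\{\Kos^\circ\},
\]
where $\Kos^\circ$ is the unframed complex.

The $G$-invariant sections of an equivariant coherent sheaf on $Z_n$ form a coherent sheaf on $Z_n\git G$. By Lemma~\ref{lem:origin} this has a localized Euler characteristic, which we denote by $\chi(R_n/G,-)$. Set
\[
\Phi_I(q)=\sum_{n\ge0}q^n\chi(R_n/G,\xi_n),\qquad \Psi(q)=\sum_{n\ge0}q^n\chi(R^\circ_n/G,\xi^\circ_n).
\]

A point of $R_n$ is \emph{cyclic} if the vectors $wf_a$ span $K$, and \emph{cocyclic} if the covectors $g_cw$ span $\bar K$. Let $R_n^+$ and $R_n^-$ be these two open sets. The group $G$ acts freely on them, and $\cM_n^\pm=R_n^\pm/G$ is smooth and projective over $R_n\git G$ \cite{King}. The representation $K$ descends to a bundle on $\cM_n^\pm$. Let $Y_n^\pm$ be the $T$-fixed subscheme of $(Z_n\cap R_n^\pm)/G$. It is projective by Lemma~\ref{lem:origin}.

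\begin{prop}\label{prop:loc}
We have $\chi(\cM_n^\pm,\xi_n)=\wt(Y_n^\pm,K)$. The contribution of a reduced isolated point $p\in Y_n^\pm$ is $\wt(K_p)$.
\end{prop}

\begin{proof}
Drop $n$ and $\pm$ from the notation, and let $A=\cM^T$. The superscripts f and m denote $T$-fixed and $T$-moving parts of bundles on $A$. The moving components of $s$ and $s'$ vanish on $A$. So $Y$ is the zero scheme of the fixed components, and $\Kos|_A=\Kos^{\rm f}\otimes\wedge^\bullet\bar\Lambda^{\rm m}$. By (T1), the self-intersection formula and compatibility with restriction,
\begin{equation}\label{eq:Tloc}
\chi(\cM,\xi)=\frac{(-1)^{nr_2}}{[U]}\,\chi\left(Y,\ \{\Kos^{\rm f}\}\,\det(N)^{-1/2}\,\frac{\wedge_{-1}\bar\Lambda^{\rm m}}{\wedge_{-1}\Omega^{\rm m}_{\cM}}\right).
\end{equation}

\emph{Step 1: passing to the normal cone.} Let $\cJ$ be the ideal of $Y$ in $A$. The differential $d$ of $\Kos^{\rm f}$ has entries in $\cJ$. It induces a differential on
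\[
\mathcal C=\bigoplus_{p,j}\wedge^p\bar\Lambda^{\rm f}\otimes\cJ^j/\cJ^{j+1}
\]
which raises $j$ by one. We claim that $\{\mathcal C\}=\{\Kos^{\rm f}\}$ in $G_0(Y)$.

Consider $d/\tau$ over the extended Rees algebra $\bigoplus_{j\in\Z}\cJ^j\tau^{-j}$, which is flat over $\C[\tau]$. The cohomology is killed by $\cJ\tau^{-1}$, so it is coherent on $Y\times\mathbb A^1$. Its class restricts to $\{\mathcal C\}$ at $\tau=0$ and to $\{\Kos^{\rm f}\}$ at $\tau=1$. The claim follows from homotopy invariance of $G_0$.

\emph{Step 2: using the full torus.} Under $\TT$, the operator $\iota_s$ is invariant and $s'\wedge$ has weight $\kappa$. Twist the $(p,j)$ summand of $\mathcal C$ by $\kappa^{-(p+j)/2}$. The differential of $\mathcal C$ then becomes $\TT$-invariant, so $\{\mathcal C\}$ lifts to a $\TT$-equivariant class $\eta$.

Record the degree $j$ by $z^j$. Let $\eta(z)$ be the resulting series of the cohomology, and let $\beta(z)$ be the series of the image of the differential, both counted with parity signs. Rank-nullity gives
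\[
\wedge_{-1}(\kappa^{-1/2}\bar\Lambda^{\rm f})\sum_j(z\kappa^{-1/2})^j\cJ^j/\cJ^{j+1}=\eta(z)+(1-z^{-1})\beta(z).
\]
The series $\eta(z)$ is a polynomial, and by \eqref{eq:regular} the other two series are regular at $z=1$. Hence, after localization,
\[
\eta=\mathfrak F_Y(\kappa^{-1/2})\,\frac{\wedge_{-1}(\kappa^{-1/2}\bar\Lambda^{\rm f})}{\wedge_{-1}(\kappa^{-1/2}\Omega_A)} .
\]

In \eqref{eq:Tloc}, replace $\{\Kos^{\rm f}\}$ by $\eta$, and twist $\bar\Lambda^{\rm m}$ and $\Omega^{\rm m}_\cM$ by $\kappa^{-1/2}$. By (T2) the result is a rational function on $\TT$ that is regular along $T$, and it restricts to \eqref{eq:Tloc}. Since the tangent class of $\cM$ is $R-\g$, we obtain
\[
\chi(\cM,\xi)=(-1)^{nr_2}\lim_{\kappa\to1}\chi\Big(Y,\ \mathfrak F_Y(\kappa^{-1/2})\big[-\kappa^{1/2}(N+U)\big]\Big).
\]
Comparing definitions,
\begin{equation}\label{eq:flip}
N+U=\tilde v(K)-X+\kappa^{-1}\bar X,\qquad X=\bar E_2K+(t_1t_2t_3)^{-1}K\bar K .
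\end{equation}
We have $[\kappa^{-1/2}\bar X]=(-1)^{\rk X}[\kappa^{1/2}X]$ and $\rk X=nr_2+n^2$. This proves the first assertion.

\emph{Step 3: isolated points.} A reduced isolated point $p$ is $\TT$-fixed, and $\mathfrak F_p=1$. The derivative of $(s,s')$ embeds $T_pA$ in $\Lambda^{\rm f}\oplus\kappa^{-1}\bar\Lambda^{\rm f}$, and the image is isotropic because $\langle s,s'\rangle=0$.

Use a subscript $j$ for the $\kappa^j$ weight space. The weight spaces $j$ and $-1-j$ of the target are dual to each other, and each has dimension $\dim\Lambda_j+\dim\Lambda_{-1-j}$. Isotropy gives
\[
\dim(T_pA)_j+\dim(T_pA)_{-1-j}\le\dim\Lambda_j+\dim\Lambda_{-1-j}.
\]
By \eqref{eq:flip} this says $v_j+v_{-1-j}\le0$ for every $j$. The diagonal weights contribute to $[-\kappa^{1/2}\tilde v(K_p)]$ the factor
\[
\prod_{j\ge0}(-1)^{v_{-1-j}}\,\big[\kappa^{j+1/2}\big]^{-v_j-v_{-1-j}} .
\]
If $\sum_jv_j<0$, this tends to $0$. Otherwise every $v_j+v_{-1-j}$ vanishes, and it equals $(-1)^{\sum_{j\ge0}v_j}$. In both cases the contribution of $p$ is $\wt(K_p)$.
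\end{proof}

\section{DT}\label{sec:DT}

\subsection{DT box configurations}\label{sec:DTbox}

A \emph{solid partition asymptotic to $I$} is an order ideal $\pi\subset\Z^4_{\ge0}$ that contains $\pi_I$ and has $\pi\setminus\pi_I$ finite. Put $K_\pi=\sum_{u\in\pi\setminus\pi_I}t^u$. The \emph{DT vertex} is
\[
V_I(q)=\sum_\pi\wt(K_\pi)\,q^{|\pi\setminus\pi_I|}.
\]
Such $\pi$ correspond to the $\Z^4$-graded quotients of $I$ of finite length. The next subsection, with Proposition~\ref{prop:loc}, shows that the weights are defined.

\subsection{DT theory and cyclic solutions}

Put $\zeta=x_1x_2x_3x_4$. Call a finitely generated $\Z^4$-graded $S$-module $Q$ \emph{thin} if, for each $u$, the $T$-weight space $Q_{\bar u}=\bigoplus_jQ_{u+j\one}$ is generated over $\C[\zeta]$ by one homogeneous element. Every monomial ideal is thin.

\begin{lem}\label{lem:thin}
If $Q$ is thin, the fixed scheme $\Quot(Q,n)^T$ consists of reduced points. They are the $\Z^4$-graded quotients of $Q$ of length $n$.
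\end{lem}
\begin{proof}
Consider a point with values in a local $\C$-algebra $\mathsf A$. It is a quotient $K=\bigoplus K_{\bar u}$ of $Q\otimes\mathsf A$, where $K_{\bar u}$ is free of some rank $r$ over $\mathsf A$ and cyclic over $\mathsf A[\zeta]$. So $K_{\bar u}$ is determined by the characteristic polynomial of $\zeta$.

Factor $\zeta$ as $x_1\cdot x_2x_3x_4$. This shows that for $k\geq1$ the trace of $\zeta^k$ on $K_{\bar u}$ is unchanged when $u$ is translated by $(1,0,0,0)$. Far translates of the weight space are zero, so all these traces vanish. The characteristic polynomial is therefore $\zeta^r$, and the kernel in degree $\bar u$ is $\zeta^rQ_{\bar u}\otimes\mathsf A$.
\end{proof}

A moment of non-diagonal degree is a function on $\cM_n^+$ of nontrivial $T$-weight, so it vanishes on $Y_n^+$. By Lemma~\ref{lem:moments}, all moments vanish on $Y_n^+$. Since the vectors $wf_a$ span $K$, we get $g=0$, and hence $\Theta=\Theta'=0$.

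The remaining equations say that the $B_i$ commute and that $\rho=0$. In other words, $e_a\mapsto f_a$ makes $K$ a quotient of $I$. Conversely, every $T$-fixed quotient gives a fixed solution with $g=0$. Thus $Y_n^+=\Quot(I,n)^T$ as schemes. Lemma~\ref{lem:thin} and Proposition~\ref{prop:loc} now give
\begin{equation}\label{eq:Vmodel}
V_I(q)=\sum_nq^n\chi(\cM_n^+,\xi_n).
\end{equation}

\subsection{The stratification identity in DT theory}

\begin{prop}\label{prop:DT}
$\Phi_I(q)=V_I(q)\,\Psi(-qy^{1/2})$.
\end{prop}

\begin{proof}
Write $R=R_n$. Let $R^{\le k}$ be the open set where the span of the vectors $wf_a$ has codimension at most $k$. Then $R^{\le0}=R^+$ and $R^{\le n}=R$.

Fix $k\ge1$ and a splitting $K=K'\oplus K''$ with $\dim K''=k$. Let $L=GL(K')\times GL(K'')$, and let $\lambda\subset L$ be the subgroup that scales $K''$ by $z$. Denote the $\lambda$-weight spaces of a representation by superscripts $(0),(1),(-1)$. Then $R^{(0)}=R_{n-k}\times R_k^\circ$. Put
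\[
D_0=R^+_{n-k}\times R_k^\circ,\qquad D=D_0\times R^{(-1)} .
\]
So $D$ is the set of points at which the vectors $wf_a$ span exactly $K'$. Let $P\subset G$ be the stabilizer of $K'$, with Lie algebra $\g^{(0)}\oplus\g^{(-1)}$. The stratum $\Sigma=R^{\le k}\setminus R^{\le k-1}$ is the smooth variety $G\times^PD$. Along $D_0$ its normal bundle $\cN$ is $R^{(1)}/\g^{(1)}$.

\emph{Step 1: the contribution of a stratum.} We follow \cite{Tel,TW}, keeping track of the action of the invariant functions. Let $\cF$ be an equivariant coherent sheaf on $Z_n$. The complexes $R\Gamma(R^{\le k},\cF)^G$ and $R\Gamma(R^{\le k-1},\cF)^G$ differ by the local cohomology $R\Gamma_\Sigma(\cF)^G$. Filter it in three stages, with all restrictions derived.
\begin{enumerate}
\item Filtering by the order of the pole along $\Sigma$ gives the cohomology on $\Sigma$ of the complexes $\cF|_\Sigma\otimes\Sym^j\cN\otimes\det\cN$, shifted by $\rk\cN$.
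\item Derived $G$-invariants on $\Sigma$ are derived $P$-invariants on $D$. The Chevalley--Eilenberg complex of $\g^{(-1)}$ replaces them by $L$-invariants, after tensoring with the exterior powers of the dual of $\g^{(-1)}$.
\item Filtering by the order of vanishing along $D_0$ replaces $D$ by $D_0$, after tensoring with the symmetric powers of the dual of $R^{(-1)}$.
\end{enumerate}

The bundle $\cN|_{D_0}$ and the duals of $\g^{(-1)}$ and $R^{(-1)}$ all have $\lambda$-weight $1$. The sheaf $\cF$ has a finite resolution by equivariant free modules on $R$, whose generators have bounded weights. So all but finitely many graded pieces have only positive weights, as do the deep terms of the third filtration. These have no $L$-invariants, and the filtrations are effectively finite.

All maps above are linear over $\cO(R)^G$. Each graded piece has finitely generated cohomology over $\cO(R^{(0)})^L$, which is finite over $\cO(R)^G$ \cite{Luna}, and is supported over $Z_n\git G$. We may therefore add localized Euler characteristics:
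\begin{equation}\label{eq:stratum}
\chi(R^{\le k}/G,\cF)-\chi(R^{\le k-1}/G,\cF)
=\chi\left(D_0/L,\ \frac{\cF|_{D_0}}{\wedge_{-1}\overline{(R-\g)^{(1)}}\cdot\wedge_{-1}\overline{(R-\g)^{(-1)}}}\right).
\end{equation}
Here the fraction is expanded in ascending powers of $z$.

\emph{Step 2: evaluation on $\xi_n$.} On $R^{(0)}$ the components of $s$ and $s'$ of nonzero $\lambda$-weight vanish. The matrices $\Theta_i,\Theta_i'$ and the moments involve only $K'$. So the remaining components are those of the framed model for $K'$ and the unframed model for $K''$. By compatibility with restriction, the right side of \eqref{eq:stratum} for $\xi_n$ is
\begin{equation}\label{eq:stratum2}
(-1)^{kr_2}\,\chi\Big(D_0/L,\ (\xi_{n-k}\boxtimes\xi_k^\circ)\,\big[-N^{(1)}-N^{(-1)}\big]\Big).
\end{equation}

Put $\Delta=\sum_{i=1}^4t_i^{-1}-1-\sum_{1\le i<j\le3}(t_it_j)^{-1}$, which has rank $0$. On $T$,
\[
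N^{(1)}=(\bar E_0-\bar E_1)K''+\Delta\,K''\bar K',\qquad
N^{(-1)}=(E_2-y)\bar K''+\Delta\,K'\bar K'' .
\]
By \eqref{eq:rankdet},
\[
\rk N^{(1)}=-\rk N^{(-1)}=k(1-r_2),\qquad \det N^{(1)}/\det N^{(-1)}=y^k .
\]
A bracket $[w]$ is asymptotic to $w^{1/2}$ as $w\to\infty$ and to $-w^{-1/2}$ as $w\to0$. Hence
\begin{equation}\label{eq:limits}
\big[-N^{(1)}-N^{(-1)}\big]=
\begin{cases}
(-1)^{k(1-r_2)}\,y^{k/2}+O(z)& \text{as } z\to0,\\
(-1)^{k(1-r_2)}\,y^{-k/2}+O(z^{-1})&\text{as } z\to\infty .
\end{cases}
\end{equation}

The class $\xi_{n-k}\boxtimes\xi_k^\circ$ has $\lambda$-weight $0$, so only the constant term of the first expansion survives in \eqref{eq:stratum2}. The stratum contributes
\[
\chi(\cM^+_{n-k},\xi_{n-k})\cdot(-y^{1/2})^k\,\chi(R_k^\circ/GL_k,\xi_k^\circ).
\]
Summing over $k$ and $n$ and using \eqref{eq:Vmodel} completes the proof.
\end{proof}

\section{PT}\label{sec:PT}

\subsection{PT box configurations}\label{sec:PTbox}

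Let $C\subset\C^4$ be the subscheme defined by $I$, and put
\[
H=H^1_\m(S/I)=\Gamma(C\setminus\{0\},\cO_C)\big/(S/I).
\]
Consider sheaves $F\supseteq\cO_C$ with no zero-dimensional subsheaf, such that $F/\cO_C$ is supported at the origin. These are the stable pairs with support $C$ when $C$ is a curve, and the $\mathrm{PT}_0$ pairs of \cite{BKP} in general. Such an $F$ embeds in $\Gamma(C\setminus\{0\},\cO_C)$, so it corresponds to the finite-length submodule $K=F/\cO_C$ of $H$.

By local duality, $H$ is the graded dual of $H^\vee=\Ext^2_S(I,\kappa S)$. So the $T$-fixed submodules of $H$ of length $n$ form the projective scheme
\[
\mathsf P_n=\Quot(H^\vee,n)^T .
\]
Let $K$ be the universal submodule. The \emph{PT vertex} is
\[
W_I(q)=\sum_{n\ge0}\wt(\mathsf P_n,K)\,q^n .
\]
When $\mathsf P_n$ consists of reduced points, the coefficient of $q^n$ is $\sum_{K\in\mathsf P_n}\wt(K)$, by Proposition~\ref{prop:loc} and the next subsection. The following lemma is the local form of a fact from \cite{CK}.

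\begin{lem}\label{lem:twolegs}
Suppose $I$ has legs $\mu_1,\dots,\mu_4$, at most two of them nonempty. Then $\mathsf P_n$ consists of reduced points, the $\Z^4$-graded submodules of $H$ of length $n$.
\end{lem}
\begin{proof}
Say $\mu_3=\mu_4=\varnothing$. Then $H=(M_1\oplus M_2)/(S/I)$, where $M_i$ has the monomials of $\Cyl_i$ as a basis. So $H_u$ is one-dimensional for
\[
u\in\Cyl_1^-\cup\Cyl_2^-\cup(\Cyl_1\cap\Cyl_2),
\]
and is zero otherwise.

A diagonal $u+\Z\one$ cannot meet both $\Cyl_1^-$ and $\Cyl_2^-$, since $u_1<u_2$ on the first and $u_2<u_1$ on the second. Suppose it misses $\Cyl_2^-$. Then each nonzero $H_u$ on it is spanned by the class of $(x^u,0)$. These $u$ form a finite interval, because $\mu_1$ and $\mu_2$ are finite order ideals, and $\zeta$ carries each basis vector to the next. So $H^\vee$ is thin, and Lemma~\ref{lem:thin} applies.
\end{proof}

\begin{example}
Let $I=(x_2,x_3,x_4)$, the ideal of a line. The unique configuration of length $n$ is $K=t_1^{-1}+\dots+t_1^{-n}$. One finds $v(K)=K+X-\kappa^{-1}\bar X$, where $X=t_4^{-1}(1-t_2^{-1})(1-t_3^{-1})K$ has rank $0$. Hence
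\[
W_I(q)=\sum_{n\ge0}q^n\prod_{i=1}^n\frac{[yt_1^i]}{[t_1^i]} .
\]
\end{example}

\begin{example}
If $C$ is a Cohen--Macaulay surface, then $H=0$ and $W_I=1$. For two planes meeting in a point, $I=(x_1,x_2)\cap(x_3,x_4)$, the module $H$ is one box at the origin. Theorem~\ref{thm:main} then evaluates the sum over all solid partitions asymptotic to these planes:
\[
V_I(q)=M(q)\left(1+q\,\frac{[t_1t_2][y]}{[t_1t_3][t_2t_3]}\right).
\]
\end{example}

\begin{example}
For the union of three coordinate axes, $\mathsf P_1=\mathbb P^1$ and $K=\cO(-1)$. This is the freely labelled box of \cite{PT,JWY}. The $T$-fixed part of $v(K)$ is $2\kappa^{-1}K-1$. Let $h(K)$ be the factor of $[-\tilde v(K)]$ coming from the moving part, regarded as a rational function of $K$. Definition~\ref{def:family} gives $\wt(\mathsf P_1,K)=-\chi(\mathbb P^1,K\,h(K))=h'(1)$.
\end{example}

\subsection{PT theory and cocyclic solutions}

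As before, Lemma~\ref{lem:moments} shows that all moments vanish on $Y_n^-$. Since the covectors $g_cw$ span $\bar K$, we now get $f=0$, and again $\Theta=\Theta'=0$.

The remaining equations say that the $B_i$ commute and that $\sigma=0$. In other words, the $g_c$ make $\bar K$ a quotient of the cokernel of the transpose of $\psi$. As $g_c$ has degree $\one-c$, this cokernel is $\Ext_S^2(I,\kappa S)=H^\vee$. Conversely, every $T$-fixed quotient of $H^\vee$ gives a fixed solution with $f=0$.

Thus $Y_n^-=\mathsf P_n$ as $\TT$-schemes, with the same bundle $K$. By Proposition~\ref{prop:loc},
\begin{equation}\label{eq:Wmodel}
W_I(q)=\sum_nq^n\chi(\cM^-_n,\xi_n).
\end{equation}

\subsection{The stratification identity in PT theory}

\begin{prop}\label{prop:PT}
$\Phi_I(q)=W_I(q)\,\Psi(-qy^{-1/2})$.
\end{prop}
\begin{proof}
Stratify $R_n$ by the dimension $k$ of the common kernel of the covectors $g_cw$. Keep the notation of the proof of Proposition~\ref{prop:DT}. The points at which this kernel is $K''$ form the set $D=D_0\times R^{(1)}$, where now $D_0=R^-_{n-k}\times R_k^\circ$. The stratum is $G\times^PD$, where $P$ is now the stabilizer of $K''$. Its normal bundle along $D_0$ is $R^{(-1)}/\g^{(-1)}$.

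So Step~1 of that proof applies with the weights $1$ and $-1$ interchanged. We obtain \eqref{eq:stratum2} again, expanded in descending powers of $z$. By the second line of \eqref{eq:limits}, the stratum contributes
\[
\chi(\cM^-_{n-k},\xi_{n-k})\cdot(-y^{-1/2})^k\,\chi(R^\circ_k/GL_k,\xi^\circ_k).
\]
Sum over $k$ and $n$ and use \eqref{eq:Wmodel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:DT} and~\ref{prop:PT} prove \eqref{eq:key}. Hence
\[
V_I(q)/W_I(q)=\Psi(-qy^{-1/2})/\Psi(-qy^{1/2})
\]
does not depend on $I$. Since $W_S=1$, this ratio is $V_S$.

It remains to check that $V_S=M$ with our signs. As in \cite{KR}, we reduce to dimension three. By the last display, the coefficient of $q^k$ in $\log V_S$ is $[y^k]$ times a function of $t$. The same is true of $\log M$, because
\[
\frac{[y]}{[y^{1/2}q][y^{1/2}q^{-1}]}=-\sum_{k\ge1}[y^k]\,q^k .
\]
So it suffices to compare the two series at $y=t_4$.

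There the factor $[y\bar K_\pi]$ vanishes if $\pi$ contains the box $(0,0,0,1)$, and only plane partitions remain. For these, $v(K_\pi)$ does not involve $t_4$, and
\[
\tilde v(K_\pi)=K_\pi-\frac{\bar K_\pi}{t_1t_2t_3}+\frac{(1-t_1)(1-t_2)(1-t_3)}{t_1t_2t_3}K_\pi\bar K_\pi
\]
is the vertex character of \cite{MNOP}. It has no constant term, so all $v_j$ vanish and $V_S$ specializes to $\sum_\pi(-q)^{|\pi|}[-\tilde v(K_\pi)]$. Okounkov's theorem \cite[Theorem 3.3.5]{Ok} states that this sum over plane partitions equals $M(q)|_{y=t_4}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
Let $I$ be the boundary condition with the given asymptotics, and put $\Pi=\prod_{i=1}^4(1-t_i)$. In \cite{CKM,BKP}, a fixed subscheme or pair with character $\mathsf Z$ contributes
\[
\pm\,q^{\rk\mathsf Z_{\rm reg}}\,[-\mathsf v]\,[y\bar{\mathsf Z}_{\rm reg}] .
\]
Here $\mathsf Z_{\rm reg}$ and $\mathsf v$ are Laurent polynomials on $T$, and both
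\[
\mathsf Z-\mathsf Z_{\rm reg}\qquad\text{and}\qquad \mathsf v+\bar{\mathsf v}-(\mathsf Z+\bar{\mathsf Z}-\Pi\,\mathsf Z\bar{\mathsf Z})
\]
depend only on the asymptotics.

On both the DT and the PT side, $\mathsf Z=\mathsf Z_0+K$, where $\mathsf Z_0$ is the character of $S/I$. Since $E=1-\Pi\mathsf Z_0$, and $\bar\Pi=\Pi$ on $T$, adding $K$ changes $\mathsf v+\bar{\mathsf v}$ by
\[
\bar EK+E\bar K-\Pi K\bar K=v(K)+\overline{v(K)} .
\]
Two Laurent polynomials with the same symmetrization differ by some $X-\bar X$, so their brackets agree up to sign. Hence the contribution of $K$ is $\pm\wt(K)\,q^{\rk K}$ times the contribution of $K=0$, and the latter is the same on both sides.

Choose each sign to be $+$. Under the hypothesis of (ii), and by Lemma~\ref{lem:twolegs} under that of (i), every $\mathsf P_n$ consists of reduced points. So the two vertices are $V_I$ and $W_I$ multiplied by a common factor, and Theorem~\ref{thm:main} applies.
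\end{proof}

\end{document}
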